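\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\off}{\mathrm{off}}
\newcommand{\dom}[1]{\stackrel{#1}{\ll}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\begin{document}
\allowdisplaybreaks
\title{Voiculescu's theorem and two problems of Halmos on $l^{p}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $1<p<\infty$. We show that (i) a form of Voiculescu's noncommutative Weyl--von Neumann theorem holds for every countable family of operators on $l^{p}$, and two such families are approximately similar exactly when their ultrapowers are similar; (ii) every operator on $l^{p}$ or $L^{p}$ has arbitrarily small compact perturbations that commute with idempotents of infinite rank and corank, whose norms are bounded by an absolute constant; and (iii) the Apostol--Foia\c{s}--Voiculescu description of the norm limits of nilpotent operators is valid on $l^{p}$. Parts (iii) and (ii) solve the seventh and eighth problems of Halmos on $l^{p}$.
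\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A number of classical theorems about operators on Hilbert space are known to remain true on $l^{p}$. Examples are the description of commutators \cite{ApostolC}, the spectral description of quasitriangular operators \cite{ApostolQ} and the West decomposition of Riesz operators \cite{DH}. Boedihardjo \cite{B} added an absorption theorem modeled on that of Voiculescu \cite{V}. Much of the approximation theory of Hilbert space operators grew out of the seventh and eighth of Halmos's ten problems \cite{Halmos}. The seventh asks whether every quasinilpotent operator is a norm limit of nilpotent operators, and what these limits are. It was solved in \cite{AV}, \cite{AFV}. The eighth asks whether every operator is a norm limit of reducible operators. It was solved in \cite{V}. As far as we know, both have remained open on $l^{p}$ for $p\neq2$. We solve them here for $1<p<\infty$, by proving a form of Voiculescu's theorem that applies to all operators on $l^{p}$.

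By \cite[Theorem 7.4]{B}, a countable family $\rho$ of operators on $l^{p}$ absorbs each family $\psi$ that it dominates (see Section 3), provided that $\psi$ acts on a space that is finite dimensional or isomorphic to $l^{p}$. (This proviso is said in \cite{B} to be automatic, but the zero operator on $l^{p}$ dominates the zero operator on $L^{p}$.) When $p\neq2$, there may be nothing to absorb. Indeed, a dominated family gives a bounded representation of the algebra that $\rho$ generates in the Calkin algebra. This algebra can be isomorphic to a simple infinite dimensional $C^{*}$-algebra \cite{BCalkin}, and then it has no nonzero bounded representation on $l^{p}$ \cite{BRep}. The dominated families that are always available come from an ultrapower of $l^{p}$. They act on $L^{p}$, which does not embed in $l^{p}$, so they cannot be absorbed as they stand.

Our main result (Theorems \ref{main} and \ref{ultra}) says that any countable configuration of operators on the ultrapower can nevertheless be reproduced on $l^{p}$. Let $\A$ be a unital algebra of countable dimension acting on $(l^{p})^{\U}$. We construct a unital algebra homomorphism $\Phi:\A\to B(l^{p})$ such that $\Phi(T^{\U})-T$ is compact whenever $T^{\U}\in\A$. On a prescribed finite subset of $\A$, these differences are as small as we wish, and $\Phi$ increases norms by at most an absolute factor. This result and its proof have the following consequences.
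\begin{enumerate}[(1)]
\item Two countable families of operators on $l^{p}$ are approximately similar if and only if their ultrapowers are similar (Corollary \ref{approx}). In particular, if $S_{n}T_{1}S_{n}^{-1}\to T_{2}$ in norm and $\sup_{n}\|S_{n}\|\|S_{n}^{-1}\|<\infty$, then $T_{1}$ is similar to a compact perturbation of $T_{2}$.
\item Every operator on $l^{p}$ or $L^{p}$ has an arbitrarily small compact perturbation that commutes with an idempotent of infinite rank and corank. The norm of the idempotent is bounded by an absolute constant (Corollary \ref{halmos8}).
\item An operator $T$ on $l^{p}$ is a norm limit of nilpotent operators if and only if its spectrum and essential spectrum are connected and contain $0$, and $T-z$ has index $0$ whenever it is semi-Fredholm (Theorem \ref{nil}). This includes all quasinilpotent operators. The index condition alone characterizes the norm limits of algebraic operators (Theorem \ref{alg}).
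\item Up to isomorphism, $B(l^{p})/K(l^{p})$ and $B(L^{p})$ have the same separable closed subalgebras (Corollary \ref{calkin}).
\end{enumerate}

The last assertion of (1) is proved in \cite[Corollary 7.7]{B} under the assumption that $T_{1}$ is norm approximately similar to $T_{1}\oplus T_{1}\oplus\ldots$. It is false on $L^{p}$ for $p\neq2$; see the remark after Corollary \ref{approx}. In (2), the bound on the idempotent takes the place of orthogonality. If one asks only for a small perturbation with some nontrivial commuting idempotent, then it is enough to disconnect the spectrum \cite{HS}. Statement (4) extends the embedding of separable $C^{*}$-algebras in \cite{BCalkin} to the largest possible class of separable algebras. We do not describe the closures of individual similarity orbits, as is done for Hilbert space in \cite{AFHV}, and we do not treat $p=1$.

The proof of the main result has two steps. First, we make the given operators almost block tridiagonal and replace the norm by the $l^{p}$ sum of the norms of the blocks. For Hilbert space operators this device is due to Boedihardjo \cite[Section 8]{B}, \cite{BCalkin}, and blocking arguments of this kind go back to \cite{JZ}. Second, we absorb the renormed family. We use quasicentral approximate identities as in \cite{Arveson} and \cite[Section 7]{B}. The new point is to work with an infinite sequence of renormings, which approach the original norm while consecutive ones stay uniformly equivalent. The proof of (3) then takes place on $L^{p}$, where Hilbert space operators act on vector valued functions. It uses the Hilbert space theorems, together with ideas of Rota \cite{Rota} and of Apostol and Morrel \cite{AM}.

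Section 2 contains the change of norm. Sections 3 and 4 provide the dominated families. The main result, together with (1), (2) and (4), is proved in Section 5. Sections 6 and 7 are devoted to (3).

All spaces are complex, $1<p<\infty$ and $\frac{1}{p}+\frac{1}{q}=1$. We write $L^{p}=L^{p}[0,1]$. An {\it $L^{p}$-space} is a Banach space isometric to some $L^{p}(\mu)$. Direct sums carry the $l^{p}$ norm, except for the direct sums of Hilbert spaces in Sections 6 and 7. The bounded and the compact operators on $\X$ are denoted by $B(\X)$ and $K(\X)$. We write $\|T\|_{e}$ for the distance from $T$ to the compact operators, $\sigma_{e}(T)$ for the set of $z$ such that $T-z$ is not Fredholm, and $[S,T]=ST-TS$. The strong and weak operator topologies are SOT and WOT. An {\it algebra homomorphism} is linear and multiplicative, but need not be bounded.

The letter $\Lambda$ always stands for a countable set, so a map $\rho:\Lambda\to B(\X)$ is just a countable family of operators. Two maps $\rho_{i}:\Lambda\to B(\X_{i})$ are {\it similar} if $\rho_{2}(\alpha)=S\rho_{1}(\alpha)S^{-1}$ for one invertible $S$ and all $\alpha$. They are {\it norm approximately similar} if there are invertible $S_{n}:\X_{1}\to\X_{2}$ such that $\sup_{n}\|S_{n}\|\|S_{n}^{-1}\|<\infty$ and
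\[\|\rho_{2}(\alpha)-S_{n}\rho_{1}(\alpha)S_{n}^{-1}\|\to0\quad\text{for all }\alpha\in\Lambda.\]
They are {\it approximately similar} if, in addition, all these differences can be taken compact.

For a Banach space $\Y$, let $L^{p}(\Y)=L^{p}([0,1];\Y)$. An operator $b:\Y\to\Y'$ acts pointwise as an operator $\wt{b}:L^{p}(\Y)\to L^{p}(\Y')$. Since $\wt{b}$ is isometrically the direct sum of any finite or countable number of copies of itself, $\|\wt{b}\|_{e}=\|\wt{b}\|=\|b\|$. If $\Y$ is a nonzero separable $L^{p}$-space, then $L^{p}(\Y)$ is isometric to $L^{p}$. The remaining notation is defined in the following places.
\begin{center}
\begin{tabular}{ll}
filtration, $|a|_{1}$, $|a|_{\off}$, $\wh{\Z}_{k}$, $\wh{a}$&Section 2\\
$\lambda$-pair, defect, $\psi\dom{\lambda}\rho$&Section 3\\
$T^{\U}$, $\X_{0}$, $T^{0}$&Section 4\\
$A\rightsquigarrow B$, $B_{O}$, $M_{O}$, $F_{O}$&Section 6
\end{tabular}
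\end{center}

\section{Blocking and change of norm}
A {\it filtration} of a Banach space is a sequence $0=P_{0},P_{1},P_{2},\ldots$ of finite rank idempotents of norm at most $1$ such that $P_{m}P_{n}=P_{\min(m,n)}$, and such that $P_{m}\to I$ and $P_{m}^{*}\to I$ in SOT. Every separable $L^{p}$-space has a filtration: realize it on a probability space and take conditional expectations onto increasing finite algebras. On $l^{p}$ we always use the coordinate projections. In this section, $\Z$ is a separable $L^{p}$-space with a fixed filtration.

The first lemma is standard; compare \cite{Arveson}, \cite[Section 3]{B}.
\begin{lemma}\label{qc}
Let $\Omega\subset B(\Z)$ be finite. Let $m\geq0$ and $\epsilon>0$. Then some convex combination $A$ of $P_{m},P_{m+1},\ldots$ satisfies $\|[A,a]\|\leq\epsilon$ for all $a\in\Omega$.
\end{lemma}
\begin{proof}
A compact operator $K$ defines a continuous function $(z,z^{*})\mapsto z^{*}(Kz)$ on the product of the weakly compact unit balls of $\Z$ and $\Z^{*}$. This embeds $K(\Z)$ isometrically in a space of continuous functions. The operators $[P_{j},a]$ are compact, uniformly bounded and tend to $0$ in SOT. By dominated convergence they tend to $0$ weakly. Now apply Mazur's theorem to the tuples $([P_{j},a])_{a\in\Omega}$.
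\end{proof}

Given integers $0=m_{0}<m_{1}<\ldots$, put $Q_{n}=P_{m_{n}}-P_{m_{n-1}}$ for $n\geq1$. Thus $\|Q_{n}\|\leq2$. For $a\in B(\Z)$, let
\[|a|_{1}=\sum_{i,j}\|Q_{i}aQ_{j}\|\quad\text{and}\quad|a|_{\off}=\sum_{|i-j|\geq2}\|Q_{i}aQ_{j}\|.\]

\begin{lemma}\label{block}
Let $\Omega_{1}\subset\Omega_{2}\subset\ldots$ be finite subsets of $B(\Z)$. Let $\delta>0$. Then there are integers $0=m_{0}<m_{1}<\ldots$ and convex combinations $A_{n}$ of $\{P_{m}:m_{n-1}\leq m\leq m_{n}\}$, for $n\geq1$, such that
\begin{enumerate}[(i)]
\item $|[A_{n},a]|_{1}\leq\delta2^{-n}$ for all $a\in\Omega_{n}$;
\item $|a|_{\off}$ is finite for all $a\in\bigcup_{n}\Omega_{n}$ and is at most $\delta$ for all $a\in\Omega_{1}$; and
\item $\|Q_{n}aQ_{n}\|\geq\frac{1}{2}\|a\|_{e}$ for all $a\in\Omega_{n}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\gamma=\delta/5$. Given $m_{n-1}$, use Lemma \ref{qc} to choose $A_{n}$ with $\|[A_{n},a]\|\leq\gamma8^{-n}$ for $a\in\Omega_{n}$. Then take $m_{n}>m_{n-1}$ so large that $A_{n}$ involves no $P_{m}$ with $m>m_{n}$, that (iii) holds, and that
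\[\|(I-P_{m_{n}})aP_{m_{n-1}}\|\leq\gamma8^{-n}\quad\text{and}\quad\|P_{m_{n-1}}a(I-P_{m_{n}})\|\leq\gamma8^{-n}\]
for $a\in\Omega_{n}$. We can achieve (iii) because, as $m_{n}\to\infty$, the operator $Q_{n}aQ_{n}$ tends in SOT to a finite rank perturbation of $a$.

If $|i-j|\geq2$, $l=\max(i,j)$ and $a\in\Omega_{l-1}$, then
\begin{equation}\label{entries}
\|Q_{i}aQ_{j}\|\leq4\gamma8^{1-l}.
\end{equation}
There are $2(l-2)$ such pairs $(i,j)$ for each $l\geq3$, and $\sum_{l\geq3}(l-2)8^{2-l}<1$. This gives (ii).

Let $a\in\Omega_{n}$. The operator $A_{n}$ commutes with every $Q_{j}$, and $A_{n}Q_{j}=0$ for $j>n$. So if $\max(i,j)\geq n+2$, then $Q_{i}[A_{n},a]Q_{j}$ vanishes unless $\min(i,j)\leq n$, in which case its norm is at most $\|Q_{i}aQ_{j}\|$. By (\ref{entries}), these entries contribute at most $2n\gamma8^{-n}$ to $|[A_{n},a]|_{1}$. Each of the other $(n+1)^{2}$ entries has norm at most $4\gamma8^{-n}$. Since $4(n+1)^{2}+2n\leq5\cdot4^{n}$, we obtain (i).
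\end{proof}

For $k\geq1$, let $\wh{\Z}_{k}$ be the space of all sequences $z=(z_{n})_{n\geq1}$ with $z_{n}\in Q_{n}\Z$ for which
\[\|z\|_{k}=\Big(\|z_{1}+\ldots+z_{k}\|^{p}+\sum_{n>k}\|z_{n}\|^{p}\Big)^{\frac{1}{p}}<\infty.\]
Thus $\wh{\Z}_{k}$ is the $l^{p}$ sum of the spaces $P_{m_{k}}\Z,Q_{k+1}\Z,Q_{k+2}\Z,\ldots$. We call these its {\it blocks} and number them $k,k+1,k+2,\ldots$. Put $\wh{\Z}=\wh{\Z}_{1}$. A finitely supported sequence is identified with its sum, so that $\bigcup_{m}P_{m}\Z$ is dense in $\Z$ and in every $\wh{\Z}_{k}$. Observe that $\wh{\Z}_{k}=\Z$ when $\Z=l^{p}$.

\begin{lemma}\label{hat}
Let $a,b\in B(\Z)$.
\begin{enumerate}[(i)]
\item $\frac{1}{3}\|z\|_{k}\leq\|z\|_{k+1}\leq2\|z\|_{k}$ for all $z$ and $k$.
\item If $\mathcal{I}\subset\mathbb{N}^{2}$ and $s=\sum_{(i,j)\in\mathcal{I}}\|Q_{i}aQ_{j}\|<\infty$, then $\sum_{(i,j)\in\mathcal{I}}Q_{i}aQ_{j}$ defines a compact operator of norm at most $2s$ from any of the spaces $\Z,\wh{\Z}_{1},\wh{\Z}_{2},\ldots$ to any of them.
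\item If $|a|_{\off}<\infty$, then the matrix $(Q_{i}aQ_{j})$ defines an operator $\wh{a}$ of norm at most $6\|a\|+2|a|_{\off}$ on every $\wh{\Z}_{k}$. On $\wh{\Z}$,
\[\tfrac{1}{2}\limsup_{n\to\infty}\|Q_{n}aQ_{n}\|\leq\|\wh{a}\|_{e}\leq6\|a\|_{e}.\]
\item If $|a|_{\off}$, $|b|_{\off}$ and $|ab|_{\off}$ are finite, then $\wh{ab}=\wh{a}\,\wh{b}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $u\in P_{m_{k}}\Z$ and $v\in Q_{k+1}\Z$ we have $\|u\|\leq\|u+v\|$ and $\|v\|\leq2\|u+v\|$. With the triangle inequality, this gives (i). In each of the spaces in (ii), the $j$th coordinate of a unit vector has norm at most $2$, and all the norms agree on $Q_{i}\Z$. This gives (ii).

With respect to the blocks of $\wh{\Z}_{k}$, each of the three central diagonals of $a$ has norm at most $2\|a\|$. The rest of the matrix consists of entries $Q_{i}aQ_{j}$ with $|i-j|\geq2$, so it is compact and has norm at most $2|a|_{\off}$ by (ii). If $K\in K(\Z)$, then $\|Q_{i}K\|\to0$. So $\limsup_{i}\|Q_{i}a\|\leq2\|a\|_{e}$, and each of the three diagonals has essential norm at most $2\|a\|_{e}$. If $z_{n}\in Q_{n}\Z$ have norm at most $1$, then $z_{n}\to0$ weakly in $\wh{\Z}$, whence $\|\wh{a}\|_{e}\geq\limsup_{n}\|Q_{n}az_{n}\|$. This proves (iii).

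For $z\in Q_{j}\Z$, the series $\sum_{l}Q_{l}bz$ converges to $bz$ in $\Z$ and to $\wh{b}z$ in $\wh{\Z}$. So the $i$th coordinate of $\wh{a}\,\wh{b}z$ is $\sum_{l}Q_{i}aQ_{l}bz=Q_{i}abz$. This proves (iv).
\end{proof}

Let $A_{n}$ be as in Lemma \ref{block}. Put $A_{j}^{(k)}=A_{j}$ for $j\geq k$ and $A_{j}^{(k)}=0$ for $j<k$. For $1\leq k\leq n$, define
\[D_{k,n}=A_{n}^{(k)}-A_{n-1}^{(k)}\quad\text{and}\quad G_{k,n}=A_{n+1}^{(k)}-A_{n-2}^{(k)}.\]
These involve only finitely many $Q_{j}$. So we may regard $D_{k,n}$ as an operator from $\wh{\Z}_{k}$ to $\Z$, and $G_{k,n}$ as an operator from $\Z$ to $\wh{\Z}_{k}$.

\begin{lemma}\label{partition}
Let $z\in\wh{\Z}_{k}$. Let $u_{n}\in\Z$, for $n\geq k$, be such that $\sum_{n}\|u_{n}\|^{p}<\infty$. Then $\sum_{n\geq k}G_{k,n}D_{k,n}z=z$,
\[\Big(\sum_{n\geq k}\|D_{k,n}z\|^{p}\Big)^{\frac{1}{p}}\leq4\|z\|_{k}\quad\text{and}\quad\Big\|\sum_{n\geq k}G_{k,n}u_{n}\Big\|_{k}\leq16\Big(\sum_{n\geq k}\|u_{n}\|^{p}\Big)^{\frac{1}{p}}.\]
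\end{lemma}
\begin{proof}
We have $A_{n}Q_{j}=Q_{j}$ for $j<n$ and $A_{n}Q_{j}=0$ for $j>n$. So $D_{k,n}$ vanishes on all blocks of $\wh{\Z}_{k}$ except those numbered $n-1$ and $n$, and the range of $G_{k,n}$ lies in the sum of the blocks numbered $n-2,\ldots,n+1$. On $\Z$, the operators $D_{k,n}$, $G_{k,n}$ and the projections onto the blocks have norm at most $2$. The two inequalities follow. Since $A_{n}A_{j}=A_{j}A_{n}=A_{j}$ for $j<n$, we have $G_{k,n}D_{k,n}=D_{k,n}$. So the identity holds for finitely supported $z$ by telescoping, and then for all $z$ by continuity.
\end{proof}

\section{Domination}
Let $\X$ be $l^{p}$ or $L^{p}$. Let $\Y$ be a separable $L^{p}$-space with a filtration. Let $\rho:\Lambda\to B(\X)$ and $\psi:\Lambda\to B(\Y)$. For $\lambda\geq1$, a {\it $\lambda$-pair} consists of operators $V:\Y\to\X$ and $E:\X\to\Y$ with $\|V\|\leq\lambda$ and $\|E\|\leq1$. If $\Lambda_{0}\subset\Lambda$ is finite and $\Pi$ is a member of the filtration of $\Y$, then the {\it defect} $d_{\Lambda_{0},\Pi}(V,E)$ is the largest of the norms of the operators
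\begin{equation}\label{defect}
(EV-I)\Pi,\qquad(V\psi(\alpha)-\rho(\alpha)V)\Pi,\qquad\Pi(E\rho(\alpha)-\psi(\alpha)E),
\end{equation}
where $\alpha\in\Lambda_{0}$. We write $\psi\dom{\lambda}\rho$ if there are $\lambda$-pairs $(V_{n},E_{n})$ such that $d_{\Lambda_{0},\Pi}(V_{n},E_{n})\to0$ for all $\Lambda_{0}$ and $\Pi$, and $V_{n}\to0$ in WOT. The condition on the defects means that $E_{n}V_{n}-I$, $V_{n}\psi(\alpha)-\rho(\alpha)V_{n}$ and $(E_{n}\rho(\alpha)-\psi(\alpha)E_{n})^{*}$ tend to $0$ in SOT. So this is the relation introduced in \cite[Section 6]{B}, and it does not depend on the filtration. Single operators are regarded as maps on a singleton.

A pair is {\it carried} by a measurable set $B$ if $V=1_{B}V$ and $E=E1_{B}$. We say that $\rho$ {\it disjointly $\lambda$-dominates} $\psi$ if the following holds. For every countable collection of finite sets $\Lambda_{j}\subset\Lambda$, members $\Pi_{j}$ of the filtration and numbers $\eta_{j}>0$, there are $\lambda$-pairs $(V_{j},E_{j})$, carried by pairwise disjoint sets, with $d_{\Lambda_{j},\Pi_{j}}(V_{j},E_{j})<\eta_{j}$. For such pairs, $E_{i}V_{j}=0$ when $i\neq j$, and
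\begin{equation}\label{disjointest}
\Big\|\sum_{j}V_{j}y_{j}\Big\|^{p}\leq\lambda^{p}\sum_{j}\|y_{j}\|^{p},\qquad\sum_{j}\|E_{j}x\|^{p}\leq\|x\|^{p}.
\end{equation}

The next lemma is essentially \cite[Lemma 6.1]{B}.
\begin{lemma}\label{disjoint}
Let $\X=l^{p}$. If $\psi\dom{\lambda}\rho$, then $\rho$ disjointly $\lambda$-dominates $\psi$.
\end{lemma}
\begin{proof}
Fix $m$, $\Lambda_{0}$, $\Pi$ and $\eta$. By induction, it is enough to find a $\lambda$-pair of defect less than $\eta$ that is carried by a finite subset of $(m,\infty)$. Let $P_{j}$ be the coordinate projections on $l^{p}$. By Lemma \ref{qc}, some convex combination $A$ of $P_{m},P_{m+1},\ldots$ satisfies $\|[A,\rho(\alpha)]\|\leq\eta/2$ for $\alpha\in\Lambda_{0}$. Let $(V_{n},E_{n})$ witness $\psi\dom{\lambda}\rho$, and consider the $\lambda$-pair
\[V=(I-P_{m})V_{n},\qquad E=E_{n}(I-A).\]
Here $EV=E_{n}(I-A)V_{n}$. Since $P_{m}V_{n}\to0$ and $AV_{n}\to0$ in SOT, the first two operators in (\ref{defect}) tend to $0$ in norm as $n\to\infty$. The third equals
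\[\Pi(E_{n}\rho(\alpha)-\psi(\alpha)E_{n})(I-A)+\Pi E_{n}[\rho(\alpha),A].\]
So the defect is less than $\eta$ for some $n$. Since $\Pi$ has finite rank, the defect of $(P_{N}V,EP_{N})$ tends to that of $(V,E)$ as $N\to\infty$.
\end{proof}

\begin{lemma}\label{amplify}
Let $\X=l^{p}$. If $\psi\dom{\lambda}\rho$, then $\wt{\psi}\dom{\lambda}\rho$, where $\wt{\psi}(\alpha)=\wt{\psi(\alpha)}\in B(L^{p}(\Y))$.
\end{lemma}
\begin{proof}
Let $(P_{m})$ be the filtration of $\Y$. Let $\mathbb{E}_{m}$ be the conditional expectation on $L^{p}(\Y)$ given by the dyadic intervals of length $2^{-m}$. It commutes with $\wt{\psi}$, and its range is isometrically the direct sum of $2^{m}$ copies of $\Y$. The operators $\Pi_{m}=\wt{P}_{m}\mathbb{E}_{m}$ form a filtration of $L^{p}(\Y)$.

Let $\Lambda_{m}$ be finite sets increasing to $\Lambda$. By Lemma \ref{disjoint}, there are $\lambda$-pairs $(V_{m,i},E_{m,i})$, for $m\geq1$ and $1\leq i\leq2^{m}$, carried by pairwise disjoint sets, with $d_{\Lambda_{m},P_{m}}(V_{m,i},E_{m,i})<4^{-m}$. Put
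\[V_{m}y=\sum_{i}V_{m,i}(\mathbb{E}_{m}y)_{i}\quad\text{and}\quad E_{m}x=(E_{m,i}x)_{i}.\]
By (\ref{disjointest}) this is a $\lambda$-pair, and $d_{\Lambda_{m},\Pi_{m}}(V_{m},E_{m})<2^{-m}$. These pairs are carried by disjoint sets, so $V_{m}\to0$ in WOT.
\end{proof}

\section{Ultrapowers}
Fix a free ultrafilter $\U$ on $\mathbb{N}$. Let $\X$ be $l^{p}$ or $L^{p}$. The class of a bounded sequence $(x_{n})$ in the ultrapower $\X^{\U}$ is written $[x_{n}]$, and $T^{\U}[x_{n}]=[Tx_{n}]$ for $T\in B(\X)$. The Banach lattice $\X^{\U}$ is an $L^{p}$-space with dual $(\X^{*})^{\U}$ \cite{Heinrich}. Let $\mathcal{F}$ be finite dimensional. Then each operator from $\mathcal{F}$ to $\X^{\U}$ has the form $y\mapsto[v_{n}y]$, and each operator from $\X^{\U}$ to $\mathcal{F}$ has the form $[x_{n}]\mapsto\lim_{\U}e_{n}x_{n}$, for bounded sequences of operators $v_{n}:\mathcal{F}\to\X$ and $e_{n}:\X\to\mathcal{F}$. We say that these sequences {\it represent} the operators. In both cases the norm of the operator is the limit along $\U$ of the norms of the terms. In particular, a contraction can be represented by contractions.

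\begin{lemma}[\cite{BL}]\label{range}
The range of a contractive idempotent on an $L^{p}$-space is an $L^{p}$-space.
\end{lemma}

The following argument is due to Lindenstrauss \cite{Lindenstrauss}.
\begin{lemma}\label{separable}
Let $\mathcal{S}\subset B(\X^{\U})$ and $\Gamma\subset\X^{\U}$ be countable. Then there is a contractive idempotent on $\X^{\U}$ that commutes with $\mathcal{S}$ and whose range is separable and contains $\Gamma$.
\end{lemma}
\begin{proof}
By enlarging countable sets countably many times, we obtain separable closed subspaces $\Z\supset\Gamma$ of $\X^{\U}$ and $\Z'$ of its dual such that $\Z$ is invariant under $\mathcal{S}$, $\Z'$ is invariant under the adjoints, and each of $\Z,\Z'$ norms the other. Let $\mathcal{N}\subset\X^{\U}$ be the annihilator of $\Z'$. Then $\|z\|\leq\|z+u\|$ for $z\in\Z$ and $u\in\mathcal{N}$, so the sum $\Z+\mathcal{N}$ is direct and closed. By reflexivity, a functional vanishing on this sum lies in $\Z'$. It is then zero, since $\Z$ norms $\Z'$. The idempotent onto $\Z$ along $\mathcal{N}$ is as required, because both subspaces are invariant under $\mathcal{S}$.
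\end{proof}

\begin{lemma}\label{lift}
Let $\rho:\Lambda\to B(\X)$. Let $\PP$ be a contractive idempotent on $\X^{\U}$ whose range $\Y$ is separable and invariant under every $\rho(\alpha)^{\U}$. Put $\psi(\alpha)=\rho(\alpha)^{\U}|_{\Y}$. Fix a filtration $(P_{m})$ of $\Y$, a member $\Pi$ of it, a finite set $\Lambda_{0}\subset\Lambda$ and $\eta>0$. Let $(w_{\alpha,n})_{n}$ represent the operator
\[w_{\alpha}=\Pi(\PP\rho(\alpha)^{\U}-\psi(\alpha)\PP):\X^{\U}\to\Pi\Y.\]
Then the following holds for all large $m$. If contractions $v_{n}$ and $E_{n}$ represent the inclusion $P_{m}\Y\to\X^{\U}$ and the operator $P_{m}\PP:\X^{\U}\to P_{m}\Y$, and if $V_{n}=v_{n}P_{m}$, then the operators
\[(E_{n}V_{n}-I)\Pi,\qquad(V_{n}\psi(\alpha)-\rho(\alpha)V_{n})\Pi,\qquad\Pi(E_{n}\rho(\alpha)-\psi(\alpha)E_{n})-w_{\alpha,n}\]
have norm less than $\eta$ for all $\alpha\in\Lambda_{0}$ and all $n$ in some member of $\U$.
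\end{lemma}
\begin{proof}
Suppose that $P_{m}$ comes after $\Pi$ in the filtration. The first operator tends to $0$ along $\U$. The second, restricted to $\Pi\Y$, represents $(P_{m}-I)\psi(\alpha)|_{\Pi\Y}$. The third represents $\Pi\psi(\alpha)(I-P_{m})\PP$. The last two operators tend to $0$ in norm as $m\to\infty$.
\end{proof}

Let $\X_{0}\subset(l^{p})^{\U}$ consist of the classes of the sequences that tend to $0$ weakly along $\U$. Identifying $l^{p}$ with the constant sequences, we have $(l^{p})^{\U}=l^{p}\oplus\X_{0}$ isometrically, and $T^{\U}=T\oplus T^{0}$ with $T^{0}\in B(\X_{0})$. Moreover,
\begin{equation}\label{calkinrep}
\|T^{0}\|=\|T\|_{e}.
\end{equation}
Indeed, $K^{0}=0$ for compact $K$, and there are unit vectors $x_{n}$ supported in $(n,\infty)$ with $\|Tx_{n}\|\geq\|T\|_{e}-\frac{1}{n}$. This is the known fact that the Calkin algebra of $l^{p}$ acts on an $L^{p}$-space; see \cite{BP}.

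\begin{lemma}\label{exist}
Let $\rho:\Lambda\to B(l^{p})$. Let $\mathcal{S}\subset B((l^{p})^{\U})$ and $\Gamma\subset\X_{0}$ be countable. Then there is a separable $L^{p}$-space $\Y$ with $\Gamma\subset\Y\subset\X_{0}$ such that
\begin{enumerate}[(i)]
\item $l^{p}\oplus\Y$ is invariant under $\mathcal{S}$;
\item $\Y$ is the range of an idempotent commuting with every $\rho(\alpha)^{\U}$; and
\item $\psi\dom{1}\rho$, where $\psi(\alpha)=\rho(\alpha)^{0}|_{\Y}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{separable}, there is a contractive idempotent with separable range containing $l^{p}$ and $\Gamma$ that commutes with $\mathcal{S}$, with every $\rho(\alpha)^{\U}$ and with the projection onto $\X_{0}$. Let $\PP$ be its product with the projection onto $\X_{0}$, and let $\Y$ be the range of $\PP$. Then $\Y$ is an $L^{p}$-space by Lemma \ref{range}, and (i) and (ii) hold. In Lemma \ref{lift} we may take $w_{\alpha,n}=0$, so we get $1$-pairs $(V_{n},E_{n})$ of arbitrarily small defect. Since $\Y\subset\X_{0}$, we also have $\lim_{\U}\|1_{[1,N]}V_{n}\|=0$ for each $N$. This gives (iii).
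\end{proof}

The next lemma is used only for the case of $L^{p}$ in Corollary \ref{halmos8}. The analogue of $\X_{0}$ is now merely invariant, and we remove the terms $w_{\alpha}$ by averaging.
\begin{lemma}\label{existLp}
Let $p>2$. Then every $\rho:\Lambda\to B(L^{p})$ disjointly $1$-dominates some $\psi:\Lambda\to B(\Y)$, where $\Y$ is a separable infinite dimensional $L^{p}$-space.
\end{lemma}
\begin{proof}
The lattice $(L^{p})^{\U}$ is the direct sum of the band $\X_{b}$ generated by the constant $1$ and the complementary band $\X_{s}$. Explicitly, $\X_{b}$ is the closure of the set of classes of sequences bounded in $L^{\infty}$, and $\X_{s}=\{[x_{n}]:\lim_{\U}\|x_{n}\|_{1}=0\}$. Likewise $(L^{q})^{\U}=\X_{b}'\oplus\X_{s}'$. The annihilator of $\X_{s}$ is $\X_{b}'$, and that of $\X_{b}$ is $\X_{s}'$.

We claim that $\X_{s}$ is invariant under every $T^{\U}$. Otherwise there is a bounded sequence $(x_{n})$ in $L^{p}$ with $\|x_{n}\|_{1}\to0$ and $\|Tx_{n}\|_{1}\geq c>0$. After passing to a subsequence, it differs from a disjointly supported sequence by a sequence with summable norms. For independent random signs $s_{n}$, we then have
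\[c^{2}N\leq\sum_{n=1}^{N}\|Tx_{n}\|_{2}^{2}=\mathbb{E}\Big\|\sum_{n=1}^{N}s_{n}Tx_{n}\Big\|_{2}^{2}\leq\|T\|^{2}\,\mathbb{E}\Big\|\sum_{n=1}^{N}s_{n}x_{n}\Big\|_{p}^{2}=O(N^{\frac{2}{p}}),\]
which is impossible.

Apply Lemma \ref{separable} to the operators $\rho(\alpha)^{\U}$, the band projection onto $\X_{s}$, and a linearly independent sequence in $\X_{s}$. Let $\PP$ be the product of the resulting idempotent and the band projection. We use the notation of Lemma \ref{lift}. The operator $w_{\alpha}$ vanishes on $\X_{s}$, so its coordinate functionals belong to $\X_{b}'$. On the other hand, $P_{m}\Y\subset\X_{s}$ and the coordinate functionals of $P_{m}\PP$ belong to $\X_{s}'$. So the pairs $(V_{n},E_{n})$ can be chosen to be carried by sets whose measures tend to $0$ along $\U$.

Since $\Pi$ has finite rank, deleting a set of sufficiently small measure from the carrier of a given pair changes the operators (\ref{defect}) arbitrarily little in norm. So if we choose pairs one after another, with carriers of rapidly decreasing measure, then we can make the carriers disjoint at an arbitrarily small cost. It therefore suffices to find, given $\Lambda_{0}$, $\Pi$ and $\eta$, a $1$-pair of defect less than $\eta$ carried by a set of measure less than $\eta$.

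Fix a basis of $\Pi\Y$ consisting of $d$ unit vectors, and let $\gamma>0$. There is $M$ such that each coordinate functional of each $w_{\alpha}$, for $\alpha\in\Lambda_{0}$, has the form $[g_{n}+g_{n}']$ with $\|g_{n}\|_{\infty}\leq M$ and $\|g_{n}'\|_{q}\leq\gamma$. Use these sequences to define $w_{\alpha,n}$. Since $q<2$, for all indices $n_{1},\ldots,n_{N}$ we have $\mathbb{E}\|\sum_{i}s_{i}g_{n_{i}}\|_{q}\leq MN^{1/2}$ and $\mathbb{E}\|\sum_{i}s_{i}g_{n_{i}}'\|_{q}\leq\gamma N^{1/q}$. Hence
\begin{equation}\label{average}
\mathbb{E}\sum_{\alpha\in\Lambda_{0}}\Big\|N^{-\frac{1}{q}}\sum_{i=1}^{N}s_{i}w_{\alpha,n_{i}}\Big\|\leq d|\Lambda_{0}|\big(MN^{\frac{1}{2}-\frac{1}{q}}+\gamma\big).
\end{equation}
Choose $\gamma$, and then $N$, so that the right side is less than $\eta/2$. By Lemma \ref{lift} and the preceding paragraph, there are indices $n_{i}$ and $1$-pairs $(V^{(i)},E^{(i)})$, for $1\leq i\leq N$, carried by disjoint sets of total measure less than $\eta$, for which the three operators in Lemma \ref{lift} (with $w_{\alpha,n_{i}}$) have norm less than $\frac{\eta}{2N}$. Fix signs for which the sum over $\alpha$ in (\ref{average}) is less than $\eta/2$, and put
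\[V=N^{-\frac{1}{p}}\sum_{i=1}^{N}s_{i}V^{(i)},\qquad E=N^{-\frac{1}{q}}\sum_{i=1}^{N}s_{i}E^{(i)}.\]
By (\ref{disjointest}) and H\"older's inequality this is a $1$-pair. Since $EV=\frac{1}{N}\sum_{i}E^{(i)}V^{(i)}$, the triangle inequality shows that its defect is less than $\eta$.
\end{proof}

\section{Voiculescu's theorem on $l^{p}$}
To absorb a family, one usually embeds infinitely many copies of it and then shifts the copies. Our embedding of $\wh{\psi}$ makes an error that comes from the blocking, and infinitely many repetitions of this error would not be compact. We therefore let the $k$th copy act on $\wh{\Y}_{k}$. The errors become summable, and the shift stays bounded by Lemma \ref{hat}(i).

\begin{lemma}\label{absorb}
Let $\X$ be $l^{p}$ or $L^{p}$. Let $\Y$ be a separable $L^{p}$-space. Suppose that $\rho:\Lambda\to B(\X)$ disjointly $\lambda$-dominates $\psi:\Lambda\to B(\Y)$. Let $\Lambda_{1}\subset\Lambda_{2}\subset\ldots$ be finite sets with union $\Lambda$, and let $0<\delta\leq\frac{1}{256}$. Suppose that $(m_{n})$ and $(A_{n})$ satisfy (i) and (ii) of Lemma \ref{block} on $\Y$ for $\Omega_{n}=\psi(\Lambda_{n})$. Put $\wh{\psi}(\alpha)=\wh{\psi(\alpha)}$. Then there is an invertible operator $S:\X\oplus\wh{\Y}\to\X$ such that
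\begin{enumerate}[(i)]
\item $\|S\|\|S^{-1}\|\leq C_{\lambda}$; and
\item $S(\rho(\alpha)\oplus\wh{\psi}(\alpha))S^{-1}-\rho(\alpha)$ is compact for all $\alpha\in\Lambda$, and its norm is at most $M\delta$ for $\alpha\in\Lambda_{1}$.
\end{enumerate}
Here $C_{\lambda}$ depends only on $\lambda$, and $M$ depends only on $\lambda$ and on the norms of $\rho(\alpha)$ and $\psi(\alpha)$ for $\alpha\in\Lambda_{1}$.
\end{lemma}
\begin{proof}
We omit $\alpha$ from the notation. We write $\approx$ between two families of operators if their difference is compact for all $\alpha$ and has norm at most $M\delta$ for $\alpha\in\Lambda_{1}$, for some $M$ as in the statement.

Let $\W=\bigoplus_{k\geq1}\wh{\Y}_{k}$ and $\Psi=\wh{\psi}\oplus\wh{\psi}\oplus\ldots$. By Lemma \ref{hat}(iii), $\Psi$ acts on $\W$ with norm at most $6\|\psi\|+2|\psi|_{\off}$. By Lemma \ref{hat}(i), the shift
\[U:\wh{\Y}\oplus\W\to\W,\qquad U(y,(w_{1},w_{2},\ldots))=(y,w_{1},w_{2},\ldots),\]
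is invertible with $\|U\|\leq2$ and $\|U^{-1}\|\leq3$. Clearly $U(\wh{\psi}\oplus\Psi)=\Psi U$.

For $1\leq k\leq n$, choose $\lambda$-pairs $(V_{k,n},E_{k,n})$, carried by pairwise disjoint sets, whose defects with respect to $\Lambda_{n}$ and $P_{m_{n+1}}$ are less than $\delta2^{-n}$. Define $L:\W\to\X$ and $R_{0}:\X\to\W$ by
\[Lw=\sum_{1\leq k\leq n}V_{k,n}D_{k,n}w_{k},\qquad R_{0}x=\Big(\sum_{n\geq k}G_{k,n}E_{k,n}x\Big)_{k\geq1}.\]
By (\ref{disjointest}) and Lemma \ref{partition}, $\|L\|\leq4\lambda$ and $\|R_{0}\|\leq16$. We shall use repeatedly that $D_{k,n}=P_{m_{n+1}}D_{k,n}$, that $G_{k,n}=G_{k,n}P_{m_{n+1}}$, and that $\sum_{1\leq k\leq n}2^{-n}=2$, the sum being over both indices.

By Lemma \ref{partition}, $R_{0}L-I$ is the sum of the finite rank operators $G_{k,n}(E_{k,n}V_{k,n}-I)D_{k,n}$, acting on the summands $\wh{\Y}_{k}$. These have norm at most $64\delta2^{-n}$. So $R_{0}L-I$ is compact and has norm at most $128\delta\leq\frac{1}{2}$.

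The operator $L\Psi-\rho L$ is the sum in SOT of the finite rank operators
\begin{equation}\label{termL}
V_{k,n}(D_{k,n}\wh{\psi}-\psi D_{k,n})+(V_{k,n}\psi-\rho V_{k,n})D_{k,n}:\wh{\Y}_{k}\to\X.
\end{equation}
Likewise, $R_{0}\rho-\Psi R_{0}$ is the sum of the finite rank operators
\begin{equation}\label{termR}
G_{k,n}(E_{k,n}\rho-\psi E_{k,n})+(G_{k,n}\psi-\wh{\psi}G_{k,n})E_{k,n}:\X\to\wh{\Y}_{k}.
\end{equation}
The operators $D_{k,n}\wh{\psi}-\psi D_{k,n}$ and $G_{k,n}\psi-\wh{\psi}G_{k,n}$ have the same matrices as $[D_{k,n},\psi]$ and $[G_{k,n},\psi]$. Suppose that $\alpha\in\Lambda_{\max(1,n-2)}$. By Lemma \ref{block}(i),
\[|[D_{k,n},\psi]|_{1}\leq3\delta2^{-n}\quad\text{and}\quad|[G_{k,n},\psi]|_{1}\leq5\delta2^{-n}.\]
So by Lemma \ref{hat}(ii), the norm of (\ref{termL}) is at most $(6\lambda+4)\delta2^{-n}$ and the norm of (\ref{termR}) is at most $26\delta2^{-n}$. For each $\alpha$ these estimates apply to all but finitely many $(k,n)$, and for $\alpha\in\Lambda_{1}$ they apply to all. Therefore $L\Psi\approx\rho L$ and $R_{0}\rho\approx\Psi R_{0}$.

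Put $R=(R_{0}L)^{-1}R_{0}$. Then $\|R\|\leq32$ and $R\approx R_{0}$, so
\begin{equation}\label{LR}
RL=I,\qquad L\Psi\approx\rho L,\qquad R\rho\approx\Psi R.
\end{equation}
Define $S:\X\oplus\wh{\Y}\to\X$ by
\[S(x,y)=(I-LR)x+LU(y,Rx).\]
Its inverse sends $z\in\X$ to $((I-LR)z+Lw,\,y)$, where $(y,w)=U^{-1}Rz$. This proves (i). By (\ref{LR}), we have $(I-LR)\rho\approx\rho(I-LR)$ and
\[LU(\wh{\psi}\oplus R\rho)\approx LU(\wh{\psi}\oplus\Psi R)=L\Psi U(I\oplus R)\approx\rho LU(I\oplus R).\]
Hence $S(\rho\oplus\wh{\psi})\approx\rho S$, and (ii) follows.
\end{proof}

When $\X=\Y=l^{p}$, we have $\wh{\psi}=\psi$, and we recover the absorption theorem of \cite{B}. In general, the change of norm alters $\Y$ but leaves $l^{p}$ as it is. Since it is multiplicative, it can also be applied to operators that mix $l^{p}$ and $\Y$. This gives the main result.

\begin{theorem}\label{main}
For each $\lambda\geq1$ there is a constant $C$, independent of $p$, with the following property. Let $\Y$ be a separable $L^{p}$-space. Let $\rho:\Lambda\to B(l^{p})$ and $\psi:\Lambda\to B(\Y)$ satisfy $\psi\dom{\lambda}\rho$. Let $\A$ be a unital subalgebra of $B(l^{p}\oplus\Y)$ of countable dimension that contains every $\rho(\alpha)\oplus\psi(\alpha)$. Let $\Omega\subset\A$ and $\Lambda_{0}\subset\Lambda$ be finite. Let $\epsilon>0$. Then there is a unital algebra homomorphism $\Phi:\A\to B(l^{p})$ such that
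\begin{enumerate}[(i)]
\item $\Phi(\rho(\alpha)\oplus\psi(\alpha))-\rho(\alpha)$ is compact for all $\alpha\in\Lambda$, and its norm is at most $\epsilon$ for $\alpha\in\Lambda_{0}$;
\item $\|\Phi(a)\|\leq C\|a\|$ for all $a\in\Omega$; and
\item $C^{-1}\|a\|_{e}\leq\|\Phi(a)\|_{e}\leq C\|a\|_{e}$ for all $a\in\A$.
\end{enumerate}
\end{theorem}
\begin{proof}
Give $\Z=l^{p}\oplus\Y$ the direct sum of the two filtrations. Let $\Lambda_{0}=\Lambda_{1}\subset\Lambda_{2}\subset\ldots$ be finite sets with union $\Lambda$. Choose increasing finite sets $\Omega_{n}\subset\A$ containing $\Omega$ and $(\rho\oplus\psi)(\Lambda_{n})$, whose union spans $\A$ and is dense in $\A$. Let $M$ be as in Lemma \ref{absorb}. Take $0<\delta\leq\frac{1}{256}$ such that $M\delta\leq\epsilon$ and $2\delta\leq\|a\|$ for all nonzero $a\in\Omega$, and apply Lemma \ref{block} to $\Z$.

By linearity, $|a|_{\off}<\infty$ for all $a\in\A$. So by Lemma \ref{hat}, the map $a\mapsto\wh{a}$ is a unital algebra homomorphism from $\A$ to $B(\wh{\Z})$, and $\|\wh{a}\|\leq7\|a\|$ for $a\in\Omega$. Also
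\begin{equation}\label{essential}
\tfrac{1}{4}\|a\|_{e}\leq\|\wh{a}\|_{e}\leq6\|a\|_{e}\quad\text{for all }a\in\A.
\end{equation}
Here the lower bound holds on $\bigcup_{n}\Omega_{n}$ by Lemma \ref{block}(iii), and extends to $\A$ by density and the upper bound.

Now $\wh{\Z}=l^{p}\oplus\wh{\Y}$ isometrically, and the image of $\rho(\alpha)\oplus\psi(\alpha)$ is $\rho(\alpha)\oplus\wh{\psi}(\alpha)$. By Lemma \ref{disjoint}, we may apply Lemma \ref{absorb} to the restrictions of the $A_{n}$ to $\Y$. With the resulting operator $S$, take $\Phi(a)=S\wh{a}S^{-1}$.
\end{proof}

\begin{theorem}\label{ultra}
There is an absolute constant $C$ with the following property. Let $\A$ be a unital subalgebra of $B((l^{p})^{\U})$ of countable dimension. Let $\Omega\subset\A$ be finite. Let $\epsilon>0$. Then there is a unital algebra homomorphism $\Phi:\A\to B(l^{p})$ such that
\begin{enumerate}[(i)]
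\item $\Phi(T^{\U})-T$ is compact if $T^{\U}\in\A$, and its norm is at most $\epsilon$ if $T^{\U}\in\Omega$; and
\item $\|\Phi(a)\|\leq C\|a\|$ for all $a\in\Omega$, and $\|\Phi(a)\|_{e}\leq C\|a\|$ for all $a\in\A$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\rho$ be a countable family that spans $\{T\in B(l^{p}):T^{\U}\in\A\}$ and includes every $T$ with $T^{\U}\in\Omega$. Apply Lemma \ref{exist} with $\mathcal{S}$ a basis of $\A$. Restrict $\A$ to $l^{p}\oplus\Y$, and compose with the homomorphism given by Theorem \ref{main} for $\lambda=1$.
\end{proof}

\begin{corollary}\label{approx}
For $\rho_{1},\rho_{2}:\Lambda\to B(l^{p})$, the following are equivalent.
\begin{enumerate}[(1)]
\item $\rho_{1}$ and $\rho_{2}$ are approximately similar.
\item $\rho_{1}$ and $\rho_{2}$ are norm approximately similar.
\item The maps $\alpha\mapsto\rho_{1}(\alpha)^{\U}$ and $\alpha\mapsto\rho_{2}(\alpha)^{\U}$ are similar.
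\end{enumerate}
\end{corollary}
\begin{proof}
Clearly (1) implies (2). If $S_{n}$ are as in (2) and are normalized so that $\|S_{n}\|=1$, then $[x_{n}]\mapsto[S_{n}x_{n}]$ is a similarity as in (3).

Let $W$ be a similarity as in (3). Let $\Lambda_{0}\subset\Lambda$ be finite and let $\epsilon>0$. Apply Theorem \ref{ultra} to the algebra generated by $W$, $W^{-1}$ and all $\rho_{i}(\alpha)^{\U}$, where $\Omega$ consists of $W$, $W^{-1}$ and the $\rho_{i}(\alpha)^{\U}$ with $\alpha\in\Lambda_{0}$. Then $S=\Phi(W)$ is invertible and $\|S\|\|S^{-1}\|\leq c$, where $c=C^{2}\|W\|\|W^{-1}\|$. Since $S\Phi(\rho_{1}(\alpha)^{\U})S^{-1}=\Phi(\rho_{2}(\alpha)^{\U})$, the operator $\rho_{2}(\alpha)-S\rho_{1}(\alpha)S^{-1}$ is compact for all $\alpha$, and its norm is at most $(1+c)\epsilon$ for $\alpha\in\Lambda_{0}$. As $c$ does not depend on $\Lambda_{0}$ or $\epsilon$, we obtain (1).
\end{proof}

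\begin{remark}
On $L^{p}$ with $p\neq2$, (2) does not imply (1). Let $\mu_{1},\mu_{2}$ be mutually singular nonatomic probability measures with support $[0,1]$, and consider multiplication by the variable on $L^{p}(\mu_{1})$ and $L^{p}(\mu_{2})$. Cutting $[0,1]$ into short intervals shows that these operators are norm approximately similar by isometries. By \cite{BMult}, neither is similar to a compact perturbation of the other.
\end{remark}

On Hilbert space, every family absorbs a faithful representation of the algebra that it generates in the Calkin algebra. On $l^{p}$ this takes the following form.
\begin{corollary}\label{faithful}
There is an absolute constant $C$ with the following property. Let $\rho:\Lambda\to B(l^{p})$. Let $\Lambda_{0}\subset\Lambda$ be finite. Let $\epsilon>0$. Then there are a space $\W$ isomorphic to $l^{p}$, a map $\tau:\Lambda\to B(\W)$ and an invertible operator $S:l^{p}\oplus\W\to l^{p}$ with $\|S\|\|S^{-1}\|\leq C$ such that
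\begin{enumerate}[(i)]
\item $S(\rho(\alpha)\oplus\tau(\alpha))S^{-1}-\rho(\alpha)$ is compact for all $\alpha\in\Lambda$, and its norm is at most $\epsilon$ for $\alpha\in\Lambda_{0}$; and
\item $\frac{1}{4}\|f(\rho)\|_{e}\leq\|f(\tau)\|_{e}\leq6\|f(\rho)\|_{e}$ for every polynomial $f$ in noncommuting variables indexed by $\Lambda$.
\end{enumerate}
\end{corollary}
\begin{proof}
In Lemma \ref{exist}, let $\Gamma$ contain a norming sequence for $f(\rho)^{0}$ for each $f$ with coefficients in $\mathbb{Q}+i\mathbb{Q}$. By (\ref{calkinrep}), $\|f(\wt{\psi})\|_{e}=\|f(\psi)\|=\|f(\rho)\|_{e}$ for all $f$. By Lemmas \ref{amplify} and \ref{disjoint}, $\rho$ disjointly $1$-dominates $\wt{\psi}$. Apply Lemma \ref{block} to $\Z=L^{p}(\Y)$, with $\bigcup_{n}\Omega_{n}$ a dense spanning subset of the unital algebra generated by $\wt{\psi}$, and then apply Lemma \ref{absorb} to $\wt{\psi}$. Let $\W=\wh{\Z}$, and let $\tau$ be the image of $\wt{\psi}$ under $a\mapsto\wh{a}$. Then (i) holds if $\delta$ is small, and (ii) follows as in (\ref{essential}). The space $\W$ is infinite dimensional and isomorphic to a complemented subspace of $l^{p}$, so it is isomorphic to $l^{p}$ \cite{Pelczynski}.
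\end{proof}

\begin{corollary}\label{halmos8}
There is an absolute constant $C$ with the following property. Let $\X$ be $l^{p}$ or $L^{p}$. Let $T_{1},\ldots,T_{r}\in B(\X)$. Let $\epsilon>0$. Then there are compact operators $K_{1},\ldots,K_{r}$ of norm at most $\epsilon$ and an idempotent $P$ commuting with every $T_{i}+K_{i}$, such that $\|P\|\leq C$ and the range and kernel of $P$ are infinite dimensional.
\end{corollary}
\begin{proof}
For $l^{p}$, and hence for $L^{2}$, take $P=S(0\oplus I)S^{-1}$ with $S$ from Corollary \ref{faithful}. For $L^{p}$ with $p>2$, use the same formula with $S$ obtained from Lemmas \ref{existLp}, \ref{block} and \ref{absorb}. For $L^{p}$ with $p<2$, take adjoints.
\end{proof}

\begin{corollary}\label{calkin}
A separable Banach algebra is isomorphic to a closed subalgebra of $B(l^{p})/K(l^{p})$ if and only if it is isomorphic to a closed subalgebra of $B(L^{p})$.
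\end{corollary}
\begin{proof}
Let $\mathcal{B}$ be a separable closed subalgebra of $B(l^{p})/K(l^{p})$, and let $\rho$ be a lift of a countable dense subset. The family $\wt{\psi}$ in the proof of Corollary \ref{faithful} gives an isometric representation of $\mathcal{B}$ on a space isometric to $L^{p}$.

Conversely, let $\mathcal{B}$ be a separable closed subalgebra of $B(L^{p})$, and let $\mathcal{B}_{0}$ be a dense subalgebra of countable dimension. The zero operator on $l^{p}$ dominates the zero operator on $\C$. By two applications of Lemma \ref{amplify}, it dominates the zero operator on $\Y=L^{p}(L^{p})$. Apply Theorem \ref{main} to the span of $I$ and $\{0\oplus\wt{b}:b\in\mathcal{B}_{0}\}$. We get
\[C^{-1}\|b\|\leq\|\Phi(0\oplus\wt{b})\|_{e}\leq C\|b\|\quad\text{for }b\in\mathcal{B}_{0},\]
and the resulting embedding of $\mathcal{B}_{0}$ in $B(l^{p})/K(l^{p})$ extends to $\mathcal{B}$.
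\end{proof}

\section{Similarity orbits on $L^{p}$}
For operators $A$ and $B$ on Banach spaces, we write $A\rightsquigarrow B$ if $B$ is a norm limit of operators similar to $A$. No bound on the similarities is assumed. This relation is transitive and respects finite direct sums. For fixed $A$, it is preserved by norm limits in $B$. Conjugating by $tI\oplus I$ and letting $t\to0$ shows that
\begin{equation}\label{degenerate}
\begin{pmatrix}A&X\\0&B\end{pmatrix}\rightsquigarrow A\oplus B.
\end{equation}

All Hilbert spaces below are separable. Every $R\in B(L^{p})$ extends to an operator $R_{\HH}=R\otimes I$ of the same norm on $L^{p}(\HH)$, for each nonzero Hilbert space $\HH$ \cite{MZ}. We have $\wt{A}R_{\HH}=R_{\HH'}\wt{A}$ for every operator $A:\HH\to\HH'$. By the decomposition method \cite{Pelczynski}, $\W\oplus L^{p}$ is isomorphic to $L^{p}$ whenever $\W$ is isomorphic to a complemented subspace of $L^{p}$, and $L^{p}(\HH)$ is isomorphic to $L^{p}$.

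\begin{lemma}\label{hilbert}
Let $A$ be an operator on an infinite dimensional Hilbert space.
\begin{enumerate}[(i)]
\item \textup{(\cite{Herrero}; see also \cite[Chapter 9]{AFHV})} If $\sigma(A)=\sigma_{e}(A)$ and this set has no isolated points, then $A\rightsquigarrow N$ for every normal operator $N$ with $\sigma(N)=\sigma(A)$.
\item \textup{(\cite{AFVQ}, \cite{VAlg})} If $A-z$ has index $0$ whenever it is semi-Fredholm, then $A$ is a norm limit of algebraic operators.
\item \textup{(\cite{AFV})} If, in addition to the hypothesis of (ii), $\sigma(A)$ and $\sigma_{e}(A)$ are connected and contain $0$, then $A$ is a norm limit of nilpotent operators.
\end{enumerate}
\end{lemma}

Let $O\subset\C$ be a nonempty bounded open set. Let $\HH_{O}$ be the Bergman space of square integrable holomorphic functions on $O$, and let $B_{O}$ be multiplication by the variable on $\HH_{O}$. For $z\in O$, the operator
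\begin{equation}\label{division}
\Delta(z):\HH_{O}\oplus\C\to\HH_{O},\qquad\Delta(z)(f,c)=(B_{O}-z)f+c1,
\end{equation}
is invertible, by division. So $B_{O}-z$ has a holomorphic left inverse on $O$ and a one dimensional cokernel there, and $\sigma(B_{O})=\overline{O}$. Put
\[M_{O}=B_{O}\oplus B_{O}\oplus\ldots\quad\text{and}\quad F_{O}=M_{O}\oplus M_{O}^{t},\]
where $M_{O}^{t}$ is the Banach space adjoint of $M_{O}$. Both $M_{O}$ and $M_{O}^{t}$ have spectrum and essential spectrum $\overline{O}$. On $O$, the function $M_{O}-z$ has a holomorphic left inverse and $M_{O}^{t}-z$ has a holomorphic right inverse. The operator $F_{O}-z$ is invertible for $z\notin\overline{O}$ and is not semi-Fredholm for $z\in\overline{O}$. We write $J:L^{p}\to L^{p}(\HH_{O})$ for the operator $x\mapsto x\otimes1$.

A {\it contour around $K$ in $O$}, for a compact set $K\subset O$, is a cycle in $O\backslash K$ with winding number $1$ about the points of $K$ and $0$ about the points outside $O$.

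The next lemma is a case of the Davis--Rosenthal theorem \cite{DR}.
\begin{lemma}\label{split}
Let $A$ and $R$ be operators on Banach spaces with $\sigma(R)\subset O$. If $A-z$ has a holomorphic right inverse on $O$, then every $\left(\begin{smallmatrix}A&X\\0&R\end{smallmatrix}\right)$ is similar to $A\oplus R$. If $A-z$ has a holomorphic left inverse on $O$, then every $\left(\begin{smallmatrix}R&X\\0&A\end{smallmatrix}\right)$ is similar to $R\oplus A$.
\end{lemma}
\begin{proof}
Let $g(z)$ be the one sided inverse, and let $\Gamma$ be a contour around $\sigma(R)$ in $O$. In the first case, $Y=\frac{1}{2\pi i}\int_{\Gamma}g(z)X(z-R)^{-1}\,dz$ satisfies
\[AY-YR=\frac{1}{2\pi i}\int_{\Gamma}\big(X(z-R)^{-1}+g(z)X\big)\,dz=X.\]
In the second case, $Y=-\frac{1}{2\pi i}\int_{\Gamma}(z-R)^{-1}Xg(z)\,dz$ satisfies $RY-YA=X$. In both cases, conjugate by $\left(\begin{smallmatrix}I&Y\\0&I\end{smallmatrix}\right)$.
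\end{proof}

The next lemma is a variant of Rota's model \cite{Rota}.
\begin{lemma}\label{rota}
If $R$ acts on a space isomorphic to $L^{p}$ and $\sigma(R)\subset O$, then $\wt{F}_{O}\rightsquigarrow\wt{F}_{O}\oplus R$.
\end{lemma}
\begin{proof}
We may assume that $R\in B(L^{p})$. Write $\HH=\HH_{O}$ and $B=B_{O}$. Since $B$ is a direct summand of $F_{O}$, it suffices to show that $\wt{B}\rightsquigarrow\wt{B}\oplus R$. Define
\[W:L^{p}(\HH)\oplus L^{p}\to L^{p}(\HH),\qquad W(f,x)=(\wt{B}-R_{\HH})f+Jx.\]
This is obtained by substituting $R$ for $z$ in (\ref{division}). More precisely, identify the domain with $L^{p}(\HH\oplus\C)$, and let $Q:\HH\oplus\C\to\HH$ be the projection. Then $W=\wt{\Delta(z)}+(z-R_{\HH})\wt{Q}$ for $z\in O$. The extensions of $R$ commute with all pointwise operators. So by Cauchy's theorem,
\[\frac{1}{2\pi i}\int_{\Gamma}\wt{\Delta(z)}^{-1}(z-R_{\HH})^{-1}\,dz\]
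is a two sided inverse of $W$, where $\Gamma$ is a contour around $\sigma(R)$ in $O$. Since $R_{\HH}J=JR$, we have $\wt{B}W(f,x)=W(\wt{B}f+Jx,Rx)$. Thus $\wt{B}$ is similar to $\left(\begin{smallmatrix}\wt{B}&J\\0&R\end{smallmatrix}\right)$, and (\ref{degenerate}) applies.
\end{proof}

\begin{lemma}\label{insert}
There is a constant $c_{p}$, depending only on $p$, with the following property. Let $\psi$ be an operator on a separable $L^{p}$-space $\Y$. Let $z_{1},\ldots,z_{k}$ be eigenvalues of both $\psi$ and $\psi^{*}$. Suppose that the union $O$ of the open discs of radius $r$ about $z_{1},\ldots,z_{k}$ contains $\sigma(\psi)$. Let $A$ be $M_{O}$ or $M_{O}^{t}$. Then there are $\theta\in B(L^{p}(\Y))$ and $R\in B(L^{p})$ such that
\[\|\theta-\wt{\psi}\|\leq c_{p}r,\qquad\sigma(R)\subset\sigma(\psi),\qquad\wt{A}\oplus R\rightsquigarrow\theta.\]
\end{lemma}
\begin{proof}
Let $N_{0}$ be a normal operator whose spectrum is the closed unit disc. Fix an operator $Z$ on $L^{p}$ similar to $\wt{N}_{0}$, and let $c_{p}=\|Z\|$. The operator $N=\bigoplus_{j=1}^{k}(z_{j}+rN_{0})$ is normal with spectrum $\overline{O}$. By Lemma \ref{hilbert}(i), there are operators $A_{n}$ similar to $A$ with $A_{n}\to N$.

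Suppose first that $A=M_{O}^{t}$. Choose unit vectors $y_{j}\in\Y$ and $y_{j}^{*}\in\Y^{*}$ with $\psi y_{j}=z_{j}y_{j}$ and $y_{j}^{*}(y_{j})=1$. Regard $\wt{\psi}$ as the direct sum of $k+1$ copies of itself. For $j\leq k$, decompose the space of the $j$th copy into $L^{p}(\C y_{j})=L^{p}$ and $L^{p}(\ker y_{j}^{*})$. The projection onto the first summand is contractive, and the $j$th copy has the form $\left(\begin{smallmatrix}z_{j}&*\\0&R_{j}\end{smallmatrix}\right)$. Hence $\sigma(R_{j})\subset\sigma(\wt{\psi})\cup\{z_{j}\}=\sigma(\psi)$.

Let $\theta$ be obtained by replacing each corner $z_{j}$ by $z_{j}+rZ$. The changes take place in different summands of an $l^{p}$ sum, so $\|\theta-\wt{\psi}\|\leq c_{p}r$. The operator $R=R_{1}\oplus\ldots\oplus R_{k}\oplus\wt{\psi}$ acts on a space isomorphic to $L^{p}$, and $\theta$ is similar to an operator of the form
\[\begin{pmatrix}\wt{N}&X\\0&R\end{pmatrix}=\lim_{n\to\infty}\begin{pmatrix}\wt{A}_{n}&X\\0&R\end{pmatrix}.\]
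By Lemma \ref{split}, each operator on the right is similar to $\wt{A}\oplus R$.

If $A=M_{O}$, choose the unit vectors so that $\psi^{*}y_{j}^{*}=z_{j}y_{j}^{*}$ and $y_{j}^{*}(y_{j})=1$. Then $L^{p}(\ker y_{j}^{*})$ is invariant, and the same construction makes $\theta$ similar to some $\left(\begin{smallmatrix}R&X\\0&\wt{N}\end{smallmatrix}\right)$. Now use the second part of Lemma \ref{split}.
\end{proof}

The spectrum of an operator may fill some holes of its essential spectrum. The rest of this section shows how to clear these holes by a small perturbation.

\begin{lemma}[\cite{Allan}, {\cite[Theorem 30.4]{Forster}}]\label{oka}
Let $G\subset\C$ be open and connected. A holomorphic function on $G$ whose values are right invertible elements of a unital Banach algebra has a holomorphic right inverse. Every holomorphic vector bundle of finite rank over $G$ is trivial.
\end{lemma}

\begin{lemma}\label{fredholm}
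Let $K\subset\C$ be an infinite compact connected set. Let $W$ be a holomorphic function from a neighborhood of $K$ to $B(l^{p})$. Suppose that $W(z)$ is Fredholm of index $0$ but not invertible, for each $z\in K$. Then there are $n\geq1$ and a holomorphic function $h$ from a neighborhood of $K$ to $B(l^{p}\oplus\C^{n})$ such that $(W(z)\oplus I_{n})-th(z)$ is invertible for all $z\in K$ and $t\neq0$.
\end{lemma}
\begin{proof}
Call two functions {\it equivalent} if one is obtained from the other by multiplying on the left and right by functions that are holomorphic and invertible near $K$. It suffices to find the perturbation for a function equivalent to $W\oplus I_{n}$.

By compactness, there is $b:\C^{n}\to l^{p}$ such that the row $(W(z)\ \ b):l^{p}\oplus\C^{n}\to l^{p}$ is surjective of index $n$ on a connected neighborhood of $K$. Since $l^{p}\oplus\C^{n}$ is isometric to $l^{p}$, Lemma \ref{oka} gives a holomorphic right inverse $v=\binom{v_{1}}{v_{2}}$. The kernels of the rows are the ranges of the holomorphic idempotents $I-v\,(W\ \ b)$. So by Lemma \ref{oka} again, there are isomorphisms $u=\binom{u_{1}}{u_{2}}$ from $\C^{n}$ onto these kernels, depending holomorphically on $z$. Then $(v\ \ u)$ is invertible, and
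\[\begin{pmatrix}I&b\\0&I_{n}\end{pmatrix}\begin{pmatrix}W&0\\0&I_{n}\end{pmatrix}\begin{pmatrix}v_{1}&u_{1}\\v_{2}&u_{2}\end{pmatrix}=\begin{pmatrix}I&0\\v_{2}&I_{n}\end{pmatrix}\begin{pmatrix}I&0\\0&u_{2}\end{pmatrix}.\]
So $W\oplus I_{n}$ is equivalent to $I\oplus u_{2}$. The determinant of $u_{2}$ vanishes on $K$, and hence near $K$.

The germs of holomorphic functions on $K$ form a principal ideal domain, since each nonzero germ is a polynomial times a unit. By the Smith normal form, $u_{2}$ is equivalent to a diagonal matrix function $D$ whose last entry is $0$. If $Z$ is the matrix of a cyclic permutation of order $n$, then $\det(D-tZ)=\pm t^{n}$. This proves the lemma.
\end{proof}

To turn this holomorphic perturbation into a perturbation of an operator, we use a realization formula of the kind studied in \cite{BGK}.
\begin{lemma}\label{holes}
Let $K\subset O$ be compact. Let $T_{0}\in B(l^{p})$ and $R\in B(L^{p})$. Suppose that the interior of $K$ contains $\sigma(R)$, $\sigma_{e}(T_{0})$ and all isolated points of $\sigma(T_{0})$. Suppose also that $T_{0}-z$ has index $0$ for all $z\notin\sigma_{e}(T_{0})$. Then $T_{0}\oplus R\oplus\wt{B}_{O}$ is a norm limit of operators with spectrum contained in $\overline{O}$.
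\end{lemma}
\begin{proof}
Let $T_{1}=T_{0}\oplus R$. We first define a holomorphic function $h$ on $\C\backslash K$, vanishing near $\infty$, such that
\begin{equation}\label{invertible}
z-T_{1}-th(z)\text{ is invertible for all }z\notin K\text{ and }t\neq0.
\end{equation}
Let $G$ be a component of $\C\backslash K$. Its closure lies in a component $G'$ of $\C\backslash\sigma_{e}(T_{0})$. By the analytic Fredholm theorem, either $\sigma(T_{0})\cap G'$ is discrete or $G'\subset\sigma(T_{0})$. In the first case, which includes the unbounded component, $z-T_{1}$ is invertible on $G$ and we put $h=0$ there. In the second case, Lemma \ref{fredholm} applies to $z-T_{0}$ on $\overline{G}$ and gives $n$ and a function $h_{0}$. Identify $\C^{n}$ with a complemented subspace of $L^{p}$, and extend $h_{0}(z)$ by zero to $l^{p}\oplus L^{p}$. Since $z-T_{1}=(I\oplus(z-R))((z-T_{0})\oplus I)$, we may put $h(z)=(I\oplus(z-R))h_{0}(z)$ on $G$.

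Now identify $l^{p}\oplus L^{p}$ with $L^{p}$ by an isomorphism. Let $\Gamma$ be a contour around $K$ in $O$, let $e_{w}:\HH_{O}\to\C$ be evaluation at $w$, and define
\[Y=\frac{1}{2\pi i}\int_{\Gamma}h(w)\wt{e}_{w}\,dw:L^{p}(\HH_{O})\to L^{p}.\]
For $z\notin\overline{O}$, Cauchy's formula gives
\[Y(z-\wt{B}_{O})^{-1}J=\frac{1}{2\pi i}\int_{\Gamma}\frac{h(w)}{z-w}\,dw=h(z).\]
Let $X_{t}=\left(\begin{smallmatrix}T_{1}&tY\\tJ&\wt{B}_{O}\end{smallmatrix}\right)$. For $z\notin\overline{O}$, the Schur complement of $z-\wt{B}_{O}$ in $z-X_{t}$ is $z-T_{1}-t^{2}h(z)$. By (\ref{invertible}), $\sigma(X_{t})\subset\overline{O}$ for $t\neq0$. Let $t\to0$.
\end{proof}

\section{Limits of nilpotent and algebraic operators on $l^{p}$}
We say that $T$ has {\it trivial index} if $T-z$ has index $0$ whenever it is semi-Fredholm. In that case $T-z$ is not semi-Fredholm for any $z\in\sigma_{e}(T)$.

\begin{lemma}\label{model}
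Let $T\in B(l^{p})$ have trivial index. Let $\epsilon>0$. Then there are
\begin{enumerate}[(a)]
\item an operator $\varphi\dom{1}T$ on a separable $L^{p}$-space;
\item a finite union $O\supset\sigma_{e}(T)$ of open discs with centers in $\sigma_{e}(T)$; and
\item an operator $T_{f}$ on a finite dimensional space, this space being $\{0\}$ if $\sigma(T)$ is connected,
\end{enumerate}
such that $T_{f}\oplus\wt{F}_{O}\rightsquigarrow\Theta$ for some operator $\Theta$ with $\|\Theta-T\oplus\varphi\|\leq\epsilon$.
\end{lemma}
\begin{proof}
Let $r=\epsilon/(3c_{p})$. Choose $z_{1},\ldots,z_{k}\in\sigma_{e}(T)$ such that $\sigma_{e}(T)\subset O_{1}$, where $O_{s}$, for $s=1,2,3$, is the union of the open discs of radius $sr$ about these points. Take $O=O_{3}$.

Since $T-z_{j}$ is not semi-Fredholm, neither $T-z_{j}$ nor $T^{*}-z_{j}$ is bounded below on a subspace of finite codimension. So there are unit vectors $x_{n}\in l^{p}$ and $x_{n}^{*}\in l^{q}$, supported in $(n,\infty)$, with $(T-z_{j})x_{n}\to0$ and $(T^{*}-z_{j})x_{n}^{*}\to0$. Then $[x_{n}]\in\X_{0}$ is an eigenvector of $T^{0}$. The functional $[x_{n}^{*}]$ vanishes on the range of $T^{0}-z_{j}$, and it is nonzero at some vector of $\X_{0}$. Apply Lemma \ref{exist} with these two vectors in $\Gamma$ for each $j$. We obtain an operator $\psi\dom{1}T$ such that each $z_{j}$ is an eigenvalue of both $\psi$ and $\psi^{*}$. By Lemma \ref{exist}(ii), $\sigma(\psi)\subset\sigma(T^{0})\subset\sigma_{e}(T)$. Take $\varphi=\wt{\psi}\oplus\wt{\psi}\oplus\wt{\psi}$. This is an isometric copy of $\wt{\psi}$, so $\varphi\dom{1}T$ by Lemma \ref{amplify}.

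Apply Lemma \ref{insert} to the three copies of $\wt{\psi}$, with $A=M_{O_{2}}$, $M_{O_{3}}$ and $M_{O_{3}}^{t}$, respectively. We obtain an operator $\Theta$ with $\|\Theta-T\oplus\varphi\|\leq\epsilon$, and operators $R_{1},R_{2},R_{3}\in B(L^{p})$ with spectra in $\sigma_{e}(T)$, such that
\begin{equation}\label{inserted}
T\oplus\wt{M}_{O_{2}}\oplus\wt{F}_{O}\oplus R_{1}\oplus R_{2}\oplus R_{3}\rightsquigarrow\Theta.
\end{equation}

By the analytic Fredholm theorem, $\sigma(T)$ has only finitely many isolated points outside $O_{1}$, and their spectral subspaces are finite dimensional. There are no such points if $\sigma(T)$ is connected. So $T$ is similar to $T_{f}\oplus T_{0}$, where $T_{f}$ is as in (c), $T_{0}\in B(l^{p})$, and all isolated points of $\sigma(T_{0})$ lie in $O_{1}$. The left side of (\ref{inserted}) is similar to $T_{f}\oplus\wt{F}_{O}\oplus X$, where
\[X=(T_{0}\oplus R_{1}\oplus\wt{B}_{O_{2}})\oplus\wt{M}_{O_{2}}\oplus R_{2}\oplus R_{3}.\]
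The operator $X$ acts on a space isomorphic to $L^{p}$. By Lemma \ref{holes}, applied to $\overline{O_{1}}\subset O_{2}$, it is a norm limit of operators with spectrum in $\overline{O_{2}}\subset O$. So $\wt{F}_{O}\rightsquigarrow\wt{F}_{O}\oplus X$ by Lemma \ref{rota}. Together with (\ref{inserted}), this gives $T_{f}\oplus\wt{F}_{O}\rightsquigarrow\Theta$.
\end{proof}

\begin{theorem}\label{alg}
For $T\in B(l^{p})$, the following are equivalent.
\begin{enumerate}[(1)]
\item $T$ is a norm limit of operators that are similar to diagonal operators with finitely many distinct entries.
\item $T$ is a norm limit of algebraic operators.
\item $T$ has trivial index.
\end{enumerate}
\end{theorem}
\begin{proof}
Clearly (1) implies (2). If $T-z$ is semi-Fredholm of nonzero index, then so is $T'-z'$ for all $T'$ near $T$ and $z'$ near $z$. Such operators $T'$ have infinite spectrum. So (2) implies (3).

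Assume (3). Let $\epsilon>0$ and apply Lemma \ref{model}. By Lemma \ref{hilbert}(ii), $F_{O}$ is a norm limit of algebraic operators. An algebraic operator on a Hilbert space is a finite upper triangular block matrix with scalar diagonal blocks, and a small perturbation makes these scalars distinct. The same applies to $T_{f}$. So $T_{f}\oplus\wt{F}_{O}$ is a norm limit of operators annihilated by polynomials with simple roots, and therefore so is $\Theta$. Let $N$ be such an operator with $\|N-T\oplus\varphi\|\leq2\epsilon$.

Apply Theorem \ref{main} to the unital algebra generated by $N$ and $T\oplus\varphi$, with $\Omega=\{N-T\oplus\varphi\}$. Then
\begin{equation}\label{descent}
\|\Phi(N)-T\|\leq\|\Phi(N-T\oplus\varphi)\|+\|\Phi(T\oplus\varphi)-T\|\leq(2C+1)\epsilon,
\end{equation}
and $\Phi(N)$ is annihilated by the same polynomial as $N$. So $l^{p}$ is the direct sum of the finitely many eigenspaces of $\Phi(N)$. Each of them is finite dimensional or isomorphic to $l^{p}$ \cite{Pelczynski}. This gives (1).
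\end{proof}

\begin{theorem}\label{nil}
An operator $T\in B(l^{p})$ is a norm limit of nilpotent operators if and only if
\begin{enumerate}[(i)]
\item $\sigma(T)$ and $\sigma_{e}(T)$ are connected and contain $0$; and
\item $T-z$ has index $0$ whenever it is semi-Fredholm.
\end{enumerate}
\end{theorem}
\begin{proof}
Suppose that $T$ is such a limit. Then (ii) holds by Theorem \ref{alg}. In a unital Banach algebra, the Riesz idempotent for a fixed contour depends continuously on the element. So every nonempty relatively open and closed subset of the spectrum of a limit of nilpotents contains $0$. Applying this in $B(l^{p})$ and in $B(l^{p})/K(l^{p})$ gives (i).

Conversely, assume (i) and (ii). Let $\epsilon>0$ and apply Lemma \ref{model}. The summand $T_{f}$ is absent, and $\overline{O}$ is connected and contains $0$. By Lemma \ref{hilbert}(iii), $F_{O}$ is a norm limit of nilpotent operators. Hence so are $\wt{F}_{O}$ and $\Theta$. Take a nilpotent operator $N$ with $\|N-T\oplus\varphi\|\leq2\epsilon$, and apply Theorem \ref{main} as in the preceding proof. Then $\Phi(N)$ is a nilpotent operator on $l^{p}$ that satisfies (\ref{descent}).
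\end{proof}

\begin{corollary}
Every quasinilpotent operator on $l^{p}$ is a norm limit of nilpotent operators.
\end{corollary}
\begin{proof}
We have $\sigma(T)=\sigma_{e}(T)=\{0\}$. Each $T-z$ is a norm limit of invertible operators, so its index is $0$ if it is semi-Fredholm. Apply Theorem \ref{nil}.
\end{proof}

\end{document}
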